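# Equilibrium states without pinching, and a negatively curved manifold on which none is mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paulin, Pollicott and Schapira proved that in pinched negative curvature the equilibrium states of the geodesic flow are exactly the finite Gibbs measures. We prove this with no pinching, smoothness, dimension or strong positive recurrence hypothesis, and for unbounded potentials. Our setting includes all proper geodesically complete CAT(−1) spaces and all nonpositively curved manifolds with a closed rank one geodesic, the group being non-elementary. We also show that the mixing hypothesis in their counting theorems, conjectured to hold always, can fail: there are arbitrarily pinched convex cocompact 3-manifolds whose closed geodesics all have length in $(\log 2)\mathbb Z$.

## 1. Introduction

### 1.1 Previous results

Let $M$ be a complete manifold of pinched negative curvature with non-elementary fundamental group, and let $F$ be a Hölder potential. The main theorem of Paulin–Pollicott–Schapira [PPS, Theorems 1.1, 1.3, 6.1] extends the case $F=0$ of Otal–Peigné [OP]. It says that the Gurevich pressure, the critical exponent and the variational pressure agree. Moreover, an equilibrium state exists exactly when the Gibbs measure $m_F$ is finite and integrates $F^-=\max(0,-F)$, and it is then $m_F/\|m_F\|$. The proof also needs bounded derivatives of the curvature; see [DT, §1]. Pit–Schapira [PS] characterised the finiteness of $m_F$ in pinched curvature.

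The strongest extensions known to me are the following.

* **Dilsavor–Thompson [DT].** On a CAT(−1) space whose limit set has finite upper box dimension, a finite Gibbs measure of a bounded Bowen potential is the unique equilibrium state. Their theorem does not treat infinite Gibbs measures.
* **Climenhaga–Thompson–Wang [CTW].** They prove a variational principle for noncompact flows with specification, including geodesic flows in unpinched negative curvature. Existence and uniqueness are obtained under strong positive recurrence, finite entropy and $\sup F<\infty$.
* **Liu–Liu [LL].** They prove the full dichotomy for $F=0$ on nonpositively curved manifolds with a closed rank one geodesic.

For $F=0$, see also Knieper [Kn] and Ricks [Ri] on compact rank one spaces, and Cavallucci [Ca] on the entropy formula.

The counting and equidistribution theorems [PPS, 1.4–1.7] also assume that $m_F$ is mixing. For finite $m_F$, this is equivalent to the length spectrum being *non-arithmetic*, that is, not contained in any $c\mathbb Z$ [PPS, Theorem 8.1]. That book describes the condition as conjecturally always satisfied. It is known for surfaces (Dal'Bo), for rank one symmetric spaces (I. Kim), for groups with parabolics (Dal'Bo–Peigné), and when the limit set is not totally disconnected (Bourdon). Choi–Kim [CK, §1] survey these cases and record the general Riemannian problem as open in 2026.

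### 1.2 The variational principle

Let $X$ be a proper, geodesically complete CAT(0) space and $\Gamma$ a discrete group of isometries, possibly with torsion. We assume:

**(H)** $\Gamma$ fixes no point of $\partial X$; some axial $a\in\Gamma$ has an axis bounding no flat half-plane; and some line with both endpoints in the limit set bounds no flat strip.

This holds for every non-elementary $\Gamma$ if $X$ is CAT(−1), and it holds in the setting of [LL].

Let $GX$ be the space of unit speed lines, with metric $\frac12\int d(v(t),v'(t))e^{-|t|}dt$ and geodesic flow $\phi_t$. Put $Y=\Gamma\backslash GX$. We often use the same letter for a line and its image in $Y$. Fix $o\in X$, write $|\gamma|=d(o,\gamma o)$, and choose lines $v_\gamma$ with $v_\gamma(0)=o$ and $v_\gamma(|\gamma|)=\gamma o$.

Let $F:Y\to\mathbb R$ be continuous, and put $\Phi(\gamma)=\int_0^{|\gamma|}F(\phi_tv_\gamma)\,dt$. We assume a Bowen property:

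**(B)** For every $R$ there is $C_R$ such that $\left|\int_0^tF(\phi_uv)\,du-\Phi(\gamma)\right|\le C_R$ whenever $t\ge0$, $d(v(0),o)\le R$ and $d(v(t),\gamma o)\le R$.

In a CAT(−1) space, the two segments compared in (B) are exponentially close away from their ends, after a time shift. Near the ends $F$ is bounded, by continuity. So (B) holds there for all uniformly locally Hölder potentials, bounded or not, and for the potentials of [PPS] and [DT]. In the presence of flats, (B) holds for $F=0$ but not for every Hölder potential.

Put
$$w_s(\gamma)=e^{\Phi(\gamma)-s|\gamma|},\qquad w_s(A)=\sum_{\gamma\in A}w_s(\gamma),\qquad Q(s)=w_s(\Gamma).$$
Let $\delta=\inf\{s:Q(s)<\infty\}$. Summing over the powers of $a$ shows that $\delta>-\infty$.

The Gurevich pressure is $P_{Gur}=\limsup_{t\to\infty}\frac1t\log\sum e^{\int_\gamma F}$. The sum is over conjugacy classes of axial elements with translation length in $[t,t+1)$ and an axis meeting $\Gamma B(o,R)$, for a fixed large $R$. The integral is over one period of such an axis.

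Let $\mathcal M_F$ be the set of invariant probability measures on $Y$ that integrate $F^-$. An *equilibrium state* is a maximiser of $h(\mu)+\int F\,d\mu$ on $\mathcal M_F$.

For $g\in\Gamma$, let $B_R(g)\subset Y$ be the image of the compact set
$$\tilde B_R(g)=\{v:\ d(v(0),o)\le R,\ d(v(|g|),go)\le R\}.$$
When $\delta<\infty$, an invariant Radon measure $m$ is *Gibbs* if it satisfies:

**(G+)** For every $R$ there is $C$ with $m(B_R(g))\le Cw_\delta(g)$ for all $g$.

**(G−)** There are $R$ and $c>0$ with $m(B_R(g))\ge cw_\delta(g)$ for all $g$.

**Theorem A.** *Assume (H) and (B).*

1. $P_{Gur}=\delta=\sup_{\mu\in\mathcal M_F}\left(h(\mu)+\int F\,d\mu\right)$.
2. *Let $\delta<\infty$. A measure in $\mathcal M_F$ is an equilibrium state if and only if it is Gibbs. There is at most one equilibrium state, and it is ergodic.*
3. *Let $\delta<\infty$. The following are equivalent, and they imply that every ergodic Gibbs measure is finite:*
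   * *(a) there is a Gibbs probability measure;*
   * *(b) for some $c>0$, $\sum_{||\gamma|-t|\le c}e^{\Phi(\gamma)}\asymp e^{\delta t}$ for $t\ge0$;*
   * *(c) $\limsup_{s\downarrow\delta}(s-\delta)Q(s)>0$.*

*In particular, if $\delta<\infty$ and $F$ is bounded below, an equilibrium state exists if and only if (b) holds.*

In the setting of [PPS], $m_F$ is Gibbs, and it is ergodic when $Q(\delta)=\infty$ [PPS, §3.8, Theorem 1.8]. So Theorem A contains their Theorem 6.1.

Part 1 was already known in many cases; the main novelty is in parts 2 and 3. They remove the dimension and boundedness hypotheses of [DT] and supply the converse missing there. They need none of the three extra hypotheses of [CTW]. They extend the uniqueness theorem of [LL] to potentials and to singular spaces.

### 1.3 Mixing can fail

**Theorem B.** *For every $\epsilon\in(0,1)$ there are a Schottky manifold $(M,g_0)=\Gamma\backslash\mathbb H^3$ of rank two and a smooth compactly supported function $f$ on $M$, with $\|f\|_{C^2}<\epsilon$, such that:*

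* *$e^{2f}g_0$ has sectional curvature in $[-1-\epsilon,-1+\epsilon]$;*
* *every closed geodesic of $e^{2f}g_0$ has length in $(\log2)\mathbb Z$.*

*Non-elementary convex cocompact manifolds with these two properties exist in every dimension at least 3.*

The dimension is optimal, by Dal'Bo's theorem for surfaces. After rescaling, these manifolds satisfy the standing hypotheses of [PPS]. Every Hölder potential on them has a unique equilibrium state, and by [PPS, Theorem 8.1] none of these is mixing. The number of closed geodesics of length at most $t$ is constant between consecutive multiples of $\log 2$, so it is not asymptotic to $e^{\delta t}/\delta t$. Hence [PPS, Corollary 1.7] is false without its mixing hypothesis.

### 1.4 Tools and credit

We use standard CAT(0) geometry [Ba]. From ergodic theory we use the formulas of Kac, Abramov and Abramov–Rokhlin, Fano's inequality, the ergodic decomposition of entropy, and the variational principle on compact spaces. We also use that all but countably many time maps of an ergodic flow are ergodic.

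Lemma 1 is a form of the extension lemmas of Abels–Margulis–Soifer, Dal'Bo–Peigné–Sambusetti and Yang [Ya]. Bounding entropy by orbit growth follows Guivarc'h's inequality for random walks. Coding returns by group elements also appears in [LL], and deducing uniqueness from Gibbs bounds goes back to Bowen. For $F=0$ in CAT(−1) spaces, the equivalence of finiteness with (b) is due to Roblin [Ro].

The new step in Theorem A is to stop orbits at an independent random time (Lemma 3). This gains exactly the amount of entropy needed to treat the equality case. The proof of Theorem B, in Section 6, is independent of the other sections.

## 2. Concatenation

Constants may depend on $X,\Gamma,o,F$ and the radii in play, but not on group elements or on $s\in[\delta,\delta+1]$.

Any ball of radius $R$ contains $\gamma o$ for boundedly many $\gamma$. Hence a point of $Y$ has boundedly many lifts $v$ with $d(v(0),o)\le R$. Looking at $v(t)$ for these lifts gives:

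**Bounded overlap.** For fixed $R$ and $c$, the sets $B_R(\gamma)$ with $||\gamma|-t|\le c$ have multiplicity bounded independently of $t$.

Let $a^\pm$ be the endpoints of the axis in (H), and let $\bar X=X\cup\partial X$. We need three facts from [Ba, Lemmas III.3.1 and III.3.3].

* **(R1)** If a line bounds no flat half-plane, its endpoints have neighbourhoods in $\bar X$ such that all geodesics from one to the other meet a fixed ball.
* **(R2)** Every point of $\partial X\setminus\{a^+\}$ is joined to $a^+$ by such a line.
* **(R3)** If $V^\pm$ are neighbourhoods of $a^\pm$, then $a^n(\bar X\setminus V^-)\subset V^+$ for all large $n$.

Fix $D\ge1$ and disjoint closed neighbourhoods $U^\pm$ of $a^\pm$ such that every geodesic from $U^-$ to $U^+$ meets $B(o,D)$. Shrink $U^\pm$ so that they miss $\bar B(o,5D)$.

Call $\gamma$ *straight* if $\gamma(\bar X\setminus U^-)\subset U^+$, or equivalently $\gamma^{-1}(\bar X\setminus U^+)\subset U^-$. Products of straight elements are straight. If $\alpha,\beta$ are straight, then $\alpha^{-1}o\in U^-$ and $\beta o\in U^+$. Together with (B), this gives
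$$\begin{gathered}d(\alpha o,[o,\alpha\beta o])\le D,\qquad |\alpha\beta|\ge|\alpha|+|\beta|-2D,\\ \Phi(\alpha\beta)=\Phi(\alpha)+\Phi(\beta)+O(1).\end{gathered}\tag{1}$$

**Lemma 1.** *There is a finite set $S\subset\Gamma$ such that, for every $g\in\Gamma$, the set $SgS$ contains a straight element $\hat g$.*

*Proof.* Otherwise, exhaust $\Gamma$ by increasing finite sets $S_n$, and choose $g_n$ with no straight element in $S_ng_nS_n$. A power of $a$ is straight, so no element occurs infinitely often among the $g_n$. We may thus assume that $g_no\to\eta$ and $g_n^{-1}o\to\zeta$ in $\partial X$. By (H), there are $k,k'\in\Gamma$ with $k\eta\ne a^-$ and $k'a^+\ne\zeta$.

By (R1) and (R2), there is a neighbourhood $V$ of $k'a^+$ such that, for large $n$, all geodesics from $g_n^{-1}o$ to $V$ meet a fixed ball. So all geodesics from $o$ to $g_nV$ pass within a fixed distance of $g_no$. Hence $g_nV\to\eta$ uniformly.

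Choose a closed neighbourhood $W$ of $\eta$ with $a^-\notin kW$. By (R3), there is $N$ with $k'a^N(\bar X\setminus U^-)\subset V$ and $a^NkW\subset U^+$. Then $a^Nk\,g_n\,k'a^N$ is straight for all large $n$, a contradiction. ∎

The map $g\mapsto\hat g$ is at most $|S|^2$-to-one, and by (B),
$$|\hat g|=|g|+O(1),\qquad \Phi(\hat g)=\Phi(g)+O(1).\tag{2}$$

From here to the end of Section 4, assume $\delta<\infty$ and $s\in(\delta,\delta+1]$.

**Lemma 2.** *There are $R_1$ and $C$ with the following property. Put*
$$\operatorname{occ}(g,\gamma)=\operatorname{Leb}\{t\in[0,|\gamma|]:\phi_tv_\gamma\in B_{R_1}(g)\}.$$
*Then for all $A\subset\Gamma$ and $g\in\Gamma$,*
$$w_s(A)^2\,w_s(g)\le C\sum_{\gamma\in\hat A\hat g\hat A}w_s(\gamma)\,\bigl(1+\operatorname{occ}(g,\gamma)\bigr).\tag{3}$$
*Moreover,*
$$Q(s)\le \frac{2C}{s-\delta}.\tag{4}$$

*Proof.* Let $\gamma=\hat\alpha\hat g\hat\beta$. By (1) and (2), $w_s(\gamma)\asymp w_s(\alpha)w_s(g)w_s(\beta)$. So for (3) it suffices to bound the number of pairs $(\alpha,\beta)$ giving a fixed $\gamma$.

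The points $\hat\alpha o$ and $\hat\alpha\hat go$ lie within $D$ of $[o,\gamma o]$, and $|\hat\alpha\hat g|=|\hat\alpha|+|g|+O(1)$. Write $\hat g=kgk'$ with $k,k'\in S$. Then, for a constant $R_1$, we have $\phi_tv_\gamma\in\hat\alpha k\tilde B_{R_1}(g)$ for all $t\in I_\alpha=[|\hat\alpha|,|\hat\alpha|+1]$.

The intervals $I_\alpha$ lie in $[0,|\gamma|+D+1]$. They have bounded multiplicity, because $d(\hat\alpha o,v_\gamma(t))\le2D+1$ on $I_\alpha$. Since $\alpha$ determines $\hat\beta$, there are $O(1+\operatorname{occ}(g,\gamma))$ pairs. This proves (3).

Taking $A=\Gamma$ and $g=1$ gives $Q^2\le C(Q-Q')$, that is, $(1/Q)'\ge1/C-1/Q$. If $Q(s)\le2C$, then (4) is clear. Otherwise $(1/Q)'\ge1/(2C)$ on $(\delta,s]$, and integration gives (4). ∎

## 3. Entropy at a random time

### Coding

Choose a Borel section $y\mapsto\tilde y$ of $GX\to Y$ minimising $d(\tilde y(0),o)$. The set $K_r=\{y:d(\tilde y(0),o)\le r\}$ is compact.

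Let $\mu$ be an invariant probability measure with $\mu(K_r)>0$, and let $\tau>0$. Let $T$ be the first return map of $\phi_\tau$ to $K_r$, and let $\nu$ be the normalised restriction of $\mu$ to $K_r$. Write $\theta(y)\in\tau\mathbb N$ for the return time. Choose a Borel map $c:K_r\to\Gamma$ with $\phi_{\theta(y)}\tilde y=c(y)\widetilde{Ty}$. Put
$$\theta_n=\sum_{i<n}\theta\circ T^i,\qquad c_n=c\cdot(c\circ T)\cdots(c\circ T^{n-1}).$$
Then $\phi_{\theta_n}\tilde y=c_n\widetilde{T^ny}$, so
$$\bigl||c_n|-\theta_n\bigr|\le2r,\qquad \Bigl|\Phi(c_n)-\int_0^{\theta_n}F(\phi_ty)\,dt\Bigr|\le C_r,\qquad y\in B_{3r}(c_n(y)).\tag{5}$$

Let $Y_r=\bigcup_{k\in\mathbb Z}\phi_{k\tau}K_r$. For $\psi$ with integrable negative part, the formulas of Kac and Abramov give
$$\mu(K_r)\int\!\!\int_0^{\theta_n}\psi\circ\phi_t\,dt\,d\nu=n\int_{Y_r}\int_0^\tau\psi\circ\phi_t\,dt\,d\mu,\qquad \mu(K_r)h_\nu(T)\le\tau h(\mu).\tag{6}$$
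The last inequality is an equality if $\mu(Y_r)=1$.

For the rest of this section, let $\mu$ be ergodic. Fix $r$ as above, and $\tau>4r$ such that $\phi_\tau$ is ergodic. Then $\mu(Y_r)=1$.

Let $y$ have law $\nu$, and let $\mathbf n\ge1$ be an independent geometric random variable of mean $N\ge2$. Put
$$\mathbf g=c_{\mathbf n}(y),\qquad \mathbf t=\theta_{\mathbf n}(y),\qquad \lambda=\tau/\mu(K_r).$$
By (6),
$$\mathbb E\int_0^{\mathbf t}\psi(\phi_ty)\,dt=\lambda N\int\psi\,d\mu.\tag{7}$$

**Lemma 3.** *The Shannon entropy of $\mathbf g$ satisfies $H(\mathbf g)\ge\lambda Nh(\mu)+\log N$.*

*Proof.* Take the product of $(T,\nu)$ with the Bernoulli shift on $\{0,1\}^{\mathbb Z}$ in which $1$ has probability $1/N$. Induce on the set where the zeroth symbol is $1$, and call the induced map $\hat T$. Its return time is a copy of $\mathbf n$. By Abramov's formula,
$$h(\hat T)\ge N\Bigl(h_\nu(T)+\frac{\log N}N\Bigr)=\lambda Nh(\mu)+\log N.$$
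It remains to show that $h(\hat T)\le H(\mathbf g)$. We may assume $H(\mathbf g)<\infty$.

Let $y_i,\mathbf g_i,\mathbf t_i,\mathbf n_i$ be the compositions of $y,\mathbf g,\mathbf t,\mathbf n$ with $\hat T^i$, and let $\mathcal G=\sigma(\mathbf g_i:i\in\mathbb Z)$. By (5), $\mathbf t_i$ is the multiple of $\tau$ nearest to $|\mathbf g_i|$. Hence $\tilde y_i=\gamma_i^{-1}\phi_{t_i}\tilde y_0$, where $\gamma_i$ and $t_i$ are $\mathcal G$-measurable and $t_i\to\pm\infty$ as $i\to\pm\infty$. Also $\mathbf n_i$ is a function of $(y_i,\mathbf t_i)$. So $\mathcal G$ and $y_0$ generate the whole σ-algebra.

Suppose two points have the same sequence $(\mathbf g_i)$. Their lines $\tilde y_0,\tilde y_0'$ are $2r$-close at all the times $t_i$. By convexity they are at constant distance, so
$$d(\tilde y_i,\tilde y_i')=d(\tilde y_0,\tilde y_0')\quad\text{for all }i.\tag{8}$$

Let $\mathcal P$ be a finite partition of the compact space $\{v:d(v(0),o)\le r\}$ whose boundary is null for the law of $\tilde y$. Let $P_i$ be the atom containing $\tilde y_i$. Given $\eta>0$, let $J$ be the atom containing $\tilde y_0$ in another finite partition, with atoms of diameter less than $\eta$.

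Take two conditionally independent samples given $(\mathcal G,J)$. By (8), $P_i\ne P_i'$ only if the $\eta$-ball about $\tilde y_i$ meets two atoms of $\mathcal P$. The probability of this event does not depend on $i$, and tends to $0$ with $\eta$. By Fano's inequality,
$$H(P_i\mid\mathcal G,J)\le H(P_i\mid P_i')\le\epsilon(\eta),\qquad\text{where }\epsilon(\eta)\to0\text{ as }\eta\to0.$$
Thus $H(P_0,\dots,P_{n-1}\mid\mathcal G)\le H(J)+n\epsilon(\eta)$, and $\mathcal P$ has zero entropy relative to $\mathcal G$. By the Abramov–Rokhlin formula, the process $(\mathbf g_i,P_i)$ has entropy at most $H(\mathbf g)$. Refining $\mathcal P$ so that its diameter tends to $0$ gives $h(\hat T)\le H(\mathbf g)$. ∎

**Proposition 4.** *Every ergodic $\mu\in\mathcal M_F$ satisfies $h(\mu)+\int F\,d\mu\le\delta$. If equality holds, then condition (c) holds and $\mu$ satisfies (G−).*

*Proof.* Let $p$ be the law of $\mathbf g$, and put $Z=w_s(\mathbf g)/(Np(\mathbf g))$. By Lemma 3, (5) and (7),
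$$\mathbb EZ\le\frac{Q(s)}N,\qquad \mathbb E\log Z\ge\lambda N\Bigl(h(\mu)+\int F\,d\mu-s\Bigr)-C,$$
with $C$ independent of $N$ and $s$. Apply Jensen's inequality, let $N\to\infty$, and then let $s\downarrow\delta$. This proves the first assertion.

Suppose equality holds, and take $s=\delta+1/N$. By (4), $\mathbb EZ$ is bounded above, and $\mathbb E\log Z$ is bounded below. Since $\log^+Z\le Z$, the expectation $\mathbb E\log^-Z$ is bounded. So there is $c_0>0$, independent of $N$, with $\mathbb P(Z\ge4c_0)\ge3/4$. Consequently
$$p(A)\ge\tfrac12\quad\Longrightarrow\quad w_s(A)\ge N\,\mathbb E\bigl[Z\,1_{\mathbf g\in A}\bigr]\ge c_0N.\tag{9}$$
Taking $A=\Gamma$ gives (c).

To prove (G−), fix $g$ and put $E=B_{R_1+D'}(g)$. Here $D'$ is a constant, specified below, depending only on $r$, $D$ and $S$. Let $A$ be the set of $\alpha\in\Gamma$ having a *witness*, meaning a pair $(v,t)$ with $t\ge 0$ and
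$$d(v(0),o)\le r,\qquad d(v(t),\alpha o)\le r,\qquad \int_0^t1_E(\phi_uv)\,du\le2\lambda N\mu(E).$$
By (7) and Markov's inequality, $p(A)\ge1/2$.

Let $\gamma=\hat\alpha\hat g\hat\beta$ with $\alpha,\beta\in A$. Up to bounded errors, $[0,|\gamma|]$ splits into three intervals of lengths $|\alpha|,|g|,|\beta|$. By (1) and convexity, on the first and third of these $v_\gamma$ stays within a constant distance $D'$ of a translated, time-shifted witness.

Suppose $[u,u+|g|]$ lies in one of these two intervals and $\phi_uv_\gamma\in B_{R_1}(g)$. Then the witness is in $E$ at the corresponding time. Therefore
$$\operatorname{occ}(g,\gamma)\le4\lambda N\mu(E)+3|g|+O(1).$$
Now (3), (4) and (9) give
$$c_0^2N^2\,w_{\delta+1/N}(g)\le C'N\bigl(N\mu(E)+|g|+1\bigr),$$
with $C'$ independent of $g$ and $N$. Divide by $N^2$ and let $N\to\infty$. We obtain $\mu(E)\ge c_0^2w_\delta(g)/C'$. ∎

By ergodic decomposition, $h(\mu)+\int F\,d\mu\le\delta$ for every $\mu\in\mathcal M_F$. In particular, $F$ is integrable for every such $\mu$.

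## 4. Gibbs measures

**Proposition 5.** *Condition (c) implies that there is a Gibbs probability measure.*

*Proof.* Define measures on $Y$ by
$$m_s=Q(s)^{-2}\sum_\gamma w_s(\gamma)\int_0^{|\gamma|}\operatorname{Dirac}_{\phi_tv_\gamma}dt.$$
The mass of $m_s$ is $(1/Q)'(s)$. By (c), $Q(s)\to\infty$ as $s\downarrow\delta$. By (c) and the mean value theorem, $(1/Q)'$ is bounded along some sequence $s_k\downarrow\delta$.

Let $m$ be a vague limit of a subsequence of $(m_{s_k})$. It is finite. It is invariant because $\|(\phi_t)_*m_s-m_s\|\le2|t|/Q(s)$.

Inequality (3) with $A=\Gamma$ reads
$$w_s(g)\le C\bigl(1/Q(s)+m_s(B_{R_1}(g))\bigr).$$
Since $B_{R_1}(g)$ is compact, $m$ satisfies (G−). In particular $m\ne0$.

We now bound $m_s(B_R(g))$ from above. The times $t>|\gamma|-|g|$ contribute at most $|g|/Q(s)$. Suppose that $0\le t\le|\gamma|-|g|$ and $\phi_tv_\gamma\in\alpha\tilde B_R(g)$, and write $\gamma=\alpha g\beta$. Then $|t-|\alpha||\le R$. Applying (B) to the three pieces of $[o,\gamma o]$ gives $w_s(\gamma)\le C'w_s(\alpha)w_s(g)w_s(\beta)$, where $C'$ depends on $R$. Summing over $\alpha$ and $\beta$,
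$$m_s(B_R(g))\le2RC'w_s(g)+|g|/Q(s).$$
The set $B_{R-1}(g)$ lies in the interior of $B_R(g)$, so $m$ satisfies (G+). Normalise $m$. ∎

**Proposition 6.** *If $m\in\mathcal M_F$ satisfies (G+), then $h(m)+\int F\,dm=\delta$.*

*Proof.* Use the coding of Section 3 for $m$, with $\tau=1$. Jensen's inequality gives $H(c)+\int\log w_s(c)\,d\nu\le\log Q(s)$. So $H(c)<\infty$, by (5) and (6). Hence $h_\nu(T)\ge\limsup_n H(c_n)/n$.

By (5) and (G+), $\nu(c_n=\gamma)\le Cw_\delta(\gamma)$, with $C$ independent of $n$ and $\gamma$. Therefore
$$H(c_n)\ge\int\!\!\int_0^{\theta_n}(\delta-F\circ\phi_t)\,dt\,d\nu-O(1).$$
Now (6) gives $h(m)\ge\int_{Y_r}\int_0^1(\delta-F\circ\phi_t)\,dt\,dm$. Let $r\to\infty$. The opposite inequality was proved in Section 3. ∎

**Proposition 7.** *Let $\mu$ be an ergodic probability measure satisfying (G−), and let $m$ be an invariant probability measure satisfying (G+). Then $m=\mu$.*

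*Proof.* Let $R$ be the radius in (G−). We first show that $\mu$-almost no line bounds a flat strip.

Let $z$ be the line in (H) that bounds no flat strip. Choose $\alpha_n,\beta_n\in\Gamma$ with $\alpha_no\to z(-\infty)$ and $\beta_no\to z(+\infty)$. Each set $B_R(\alpha_n^{-1}\beta_n)$ has positive measure, so almost every orbit meets all of them.

Suppose such a line bounds a strip of width $\rho>0$. For each $n$, some translate of this strip has both boundary lines passing within $R+\rho$ of $\alpha_no$ and of $\beta_no$. By (R1), these strips meet a fixed ball. A subsequence converges to a strip of width $\rho$ whose boundary lines have the same endpoints as $z$. By the flat strip theorem, $z$ bounds a flat strip, a contradiction.

Let $E$ be the flow-invariant, $\mu$-null set of points that are not generic for $\mu$, with test functions in $C_c(Y)$. By dominated convergence, it suffices to prove $m(E)=0$.

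Otherwise, choose a compact $\Delta\subset E$ with $m(\Delta)>0$, and $r\ge R$ with $m(Y\setminus K_r)<m(\Delta)/4$. For $t>2r$, let $W_t$ be the union of the sets $B_{3r}(\gamma)$, with $||\gamma|-2t|\le2r$, that meet $\phi_{-t}\Delta$. It contains $\phi_{-t}\Delta\cap K_r\cap\phi_{-2t}K_r$, so $m(W_t)\ge m(\Delta)/2$. By (G+), (G−) and bounded overlap, $\mu(W_t)\ge c>0$ with $c$ independent of $t$.

Let $\Delta_t\subset Y$ consist of the lines $v$ such that some lift $v'$ of a point of $\Delta$ satisfies $d(v(u),v'(u))\le6r$ for all $|u|\le t$. These compact sets decrease with $t$. By convexity, $\phi_tW_t\subset\Delta_{t-2r}$. Hence $\mu(\bigcap_t\Delta_t)\ge c$.

By compactness, each line in this intersection is parallel to a lift of a point of $\Delta$. If the line bounds no flat strip, it is a time shift of that lift, so it belongs to $E$. Thus $\mu(E)>0$, a contradiction. ∎

## 5. Proof of Theorem A

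**Part 1.** The supremum is at most $\delta$ by Section 3. For the converse we allow $\delta=\infty$.

Let $(\gamma_j)_{j\in\mathbb Z}$ be straight elements. Define $g_0=1$ and $g_j=g_{j-1}\gamma_j$ for $j\in\mathbb Z$. By (1), and since $|\gamma_j|>5D$, the segments $[g_{-i}o,g_io]$ subconverge to a line $v$. There are times $t_j$ with
$$t_0=0,\qquad d(v(t_j),g_jo)\le D,\qquad \bigl|t_j-t_{j-1}-|\gamma_j|\bigr|\le2D.\tag{10}$$

Fix $\delta'<\delta$. By Lemma 1 and (2), there are arbitrarily large $n$ for which the set $A$ of straight elements with $n\le|\gamma|<n+1$ satisfies
$$\sum_{\gamma\in A}e^{\Phi(\gamma)}\ge e^{\delta'n}.\tag{11}$$
Implied constants below do not depend on $n$ or $k$. Let $\Omega\subset Y$ be the compact invariant set of lines staying within $n+1+3D$ of $\Gamma o$.

Repeating a word $\omega=(\gamma_1,\dots,\gamma_k)\in A^k$ periodically gives a line $v_\omega\in\Omega$ as in (10). There are $e^{O(k)}$ possibilities for $(\lfloor t_j\rfloor)_{0\le j\le k}$. So, by (B) and (11), some set $W$ of words shares the same integers $(n_j)$ and satisfies
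$$\sum_{\omega\in W}\exp\int_0^{n_k}F(\phi_tv_\omega)\,dt\ge e^{k\delta'n-O(k)},\qquad n_k=kn+O(k).$$

Choose $\eta>0$ so small that $\eta$-close points of $\Omega$ have $F$-values within $1/n$, and have lifts that stay $1$-close during $[0,n+2D+2]$.

Suppose that $\omega\in W$ and that $v_\omega$ lies in the $(n_k,\eta)$-Bowen ball about $y\in\Omega$. Then, for each $j$, one of the boundedly many lifts of $\phi_{n_{j-1}}y$ based in $\bar B(o,D+2)$ is within $D+2$ of $\gamma_jo$ at time $n_j-n_{j-1}$. So, for given $y$, there are only $e^{O(k)}$ such words.

It follows that every $(n_k,\eta)$-spanning set of $\Omega$ has partition sum at least $e^{k\delta'n-O(k)}$. The topological pressure of $F$ on $\Omega$ is therefore at least $\delta'-O(1/n)$. By the compact variational principle, the supremum in part 1 is at least $\delta$.

The inequality $P_{Gur}\le\delta$ follows from (B), by choosing in each conjugacy class a representative with an axis meeting $B(o,R)$.

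Conversely, let $\gamma$ be straight, and apply (10) to the constant sequence $\gamma$. The endpoints of $v$ are fixed by $\gamma$ and lie in $U^\pm$, so all lines joining them meet $B(o,D)$. Their union splits as $\Sigma\times\mathbb R$ with $\Sigma$ bounded, and $\gamma$ fixes the circumcentre of $\Sigma$. Thus $\gamma$ is axial, and all its axes meet $B(o,D)$. Its translation length is $|\gamma|+O(1)$, and $\int_\gamma F=\Phi(\gamma)+O(1)$.

If $g^{-1}\gamma g$ is also straight, then $go$ lies within $D$ of any given axis of $\gamma$. So $\gamma$ has $O(|\gamma|)$ straight conjugates. Now (11) gives $P_{Gur}\ge\delta$ whenever $R\ge D$.

**Part 2.** A Gibbs measure in $\mathcal M_F$ is an equilibrium state, by Proposition 6.

Conversely, almost every ergodic component of an equilibrium state is an equilibrium state. So if an equilibrium state exists, Propositions 4 and 5 provide a Gibbs probability measure $m$. By Propositions 4 and 7, every ergodic equilibrium state equals $m$. Hence $m$ is the only equilibrium state, and it is ergodic.

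**Part 3.** The implication (b)⇒(c) follows by summation, and (c)⇒(a) is Proposition 5.

Assume (a), and choose $r$ with $m(K_r)\ge3/4$. The set $K_r\cap\phi_{-t}K_r$ has measure at least $1/2$, and it is covered by the sets $B_{3r}(\gamma)$ with $||\gamma|-t|\le2r$. So (G+) gives the lower bound in (b). The upper bound follows from (G−) and bounded overlap.

Finally, assume (b), and let $m$ be an ergodic Gibbs measure. By (G−) and bounded overlap, $\inf_{t\ge0}m(K\cap\phi_{-t}K)>0$ for some compact $K$. If $m$ were infinite, the mean ergodic theorem would force the Cesàro averages of this quantity to tend to $0$. So $m$ is finite. ∎

## 6. Proof of Theorem B

We use a classical fact from geometric optics. If $|dU|=1$, the gradient lines of $U$ are geodesics, and length along them is the increment of $U$.

We shall arrange that every closed geodesic is a union of gradient lines of finitely many such functions, which match up to sign and additive constants in $(\log2)\mathbb Z$. Their level surfaces are saddles. The conformal factor is used only to rotate these saddles slowly through a right angle.

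### Step 1. Four coordinate systems

Let $\mathbb H^3=\{(x,y,z):z>0\}$ with its hyperbolic metric $g_0$. Put $o=(0,0,1)$ and $\Pi=\{y=0\}$, and use the boundary coordinate $\zeta=x+iy$.

The isometry $\rho:\zeta\mapsto(\zeta-1)/(\zeta+1)$ fixes $o$, preserves $\Pi$, and cyclically permutes
$$\xi_0=\infty,\qquad\xi_1=1,\qquad\xi_2=0,\qquad\xi_3=-1.$$
Indices are taken modulo 4, and $\bar i=i+2$. Define
$$(u_0,p_0,q_0)=\Bigl(\log\frac{y^2+z^2}{z},\ x,\ \frac{y}{y^2+z^2}\Bigr),$$
$$(u_2,p_2,q_2)=\Bigl(-\log\frac{x^2+z^2}{z},\ \frac{x}{x^2+z^2},\ y\Bigr).$$
For $i=0,2$, put $(u_{i+1},p_{i+1},q_{i+1})=(u_i,p_i,q_i)\circ\rho^{-1}$.

Each triple is a global coordinate system, and
$$|du_i|=1,\qquad dp_i(\nabla u_i)=dq_i(\nabla u_i)=0,\qquad \Pi=\{q_i=0\}.$$
Indeed, $(q_0,e^{-u_0})$ is the image of $(y,z)$ under inversion in the unit circle, which is an isometry of the hyperbolic half-plane. The case $i=2$ follows by exchanging $x$ and $y$.

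Let $b_i$ be the Busemann function that increases towards $\xi_i$ and vanishes at $o$. Then $b_0=\log z$ and $b_2=\log\frac z{x^2+y^2+z^2}$, so
$$u_0-b_0=\log\Bigl(1+\frac{y^2}{z^2}\Bigr),\qquad u_2-b_2=\log\Bigl(1+\frac{y^2}{x^2+z^2}\Bigr).$$
Hence $u_i=b_i$ and $\nabla u_i=\nabla b_i$ along $\Pi$.

At a point of $\Pi$, take an orthonormal basis $(e_1,e_2)$ of $(\nabla u_i)^\perp$ with $e_1$ tangent and $e_2$ normal to $\Pi$. The Hessian of $b_i$ on this plane is $-I$. So the Hessian of $u_i$ on it is $\operatorname{diag}(-1,\kappa_i)$, where
$$\kappa_0=1,\qquad\kappa_2=\frac{z^2-x^2}{z^2+x^2},\qquad\kappa_{i+1}=\kappa_i\circ\rho^{-1}\quad(i=0,2).$$

Let $\ell_{ij}\subset\Pi$ be the line from $\xi_i$ to $\xi_j$. These six lines are the sides and diagonals of an ideal square. They are disjoint, except that the diagonals cross at $o$. Along $\ell_{ij}$, $\kappa_i$ tends to $1$ at $\xi_i$. On the diagonal $\ell_{i\bar i}$ it is identically $1$.

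On $\ell_{ij}$ the sum $u_i+u_j$ is a constant $c_{ij}$. Using $b_1=\log\frac{2z}{(x-1)^2+y^2+z^2}$ and the symmetry $\rho$, we find
$$c_{ij}=0\ \text{ on the diagonals},\qquad c_{ij}=\log2\ \text{ on the sides}.\tag{12}$$

### Step 2. Rotating the saddle

Fix a small $\epsilon_1\in(0,1)$ and a pair $i<j$. Parametrise $\ell_{ij}$ by $t=-u_i=u_j-c_{ij}$. The parallel frame $(e_1,e_2)$ gives Fermi coordinates $(t,w)\in\mathbb R\times\mathbb R^2$. In them, $g_0$ is the sum of $\cosh^2|w|\,dt^2$ and a metric on the $w$-plane equal to $|dw|^2$ up to $O(|w|^2)$.

Consequently, a smooth function $U=t+\frac12\langle A(t)w,w\rangle+O(|w|^3)$, with $A$ symmetric, satisfies
$$|dU|^2=1+\langle(A'+A^2-I)w,w\rangle+O(|w|^3).\tag{13}$$
By Step 1,
$$-u_i=t+\tfrac12\langle A^-w,w\rangle+E^-,\qquad u_j-c_{ij}=t+\tfrac12\langle A^+w,w\rangle+E^+,$$
where $E^\pm=O(|w|^3)$, $A^-=\operatorname{diag}(1,-\kappa_i)$ and $A^+=\operatorname{diag}(-1,\kappa_j)$.

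By (13), both $A^\pm$ solve $A'+A^2=I$. Put $J=\operatorname{diag}(1,-1)$. Then $A^-\to J$ as $t\to-\infty$ and $A^+\to-J$ as $t\to+\infty$, with derivatives tending to $0$.

There are $t_-<t_+$ and a smooth path $A(t)$ of symmetric matrices such that
$$A=A^-\text{ for }t\le t_-,\qquad A=A^+\text{ for }t\ge t_+,\qquad\|A'+A^2-I\|\le\epsilon_1.\tag{14}$$
To construct it, interpolate from $A^-$ to $J$ far to the left. Then conjugate $J$ by a rotation whose angle increases slowly from $0$ to $\pi/2$; this keeps $A^2=I$ and ends at $-J$. Finally, interpolate to $A^+$ far to the right. On a diagonal, $A^-\equiv J$ and $A^+\equiv-J$, so there we also arrange that $t_->0$.

Let $\psi(t)$ be smooth, equal to $0$ for $t\le t_-$ and to $1$ for $t\ge t_+$. Put
$$U_{ij}=t+\tfrac12\langle Aw,w\rangle+(1-\psi)E^-+\psi E^+.$$
This function equals $-u_i$ for $t\le t_-$ and $u_j-c_{ij}$ for $t\ge t_+$.

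Fix a smooth cutoff $\chi$ on $\mathbb R^2$, equal to $1$ for $|w|\le1$ and to $0$ for $|w|\ge2$. For small $r>0$, put
$$f_{ij}=\chi(w/r)\,\log|dU_{ij}|_{g_0}.$$
This function is smooth and supported in $[t_-,t_+]\times\{|w|\le2r\}$. By (13) and (14), its second derivatives in $w$ are at most $C\epsilon_1+O(r)$, where $C$ depends only on $\chi$. All its other derivatives of order at most two are $O(r)$. So $\|f_{ij}\|_{C^2}\le C'\epsilon_1$ for small $r$, with $C'$ an absolute constant.

Each of the six segments $\ell_{ij}([t_-,t_+])$ misses the other five lines. So, for small $r$, the support of each $f_{ij}$ misses the other lines and the other supports. Put
$$f_0=\sum_{i<j}f_{ij},\qquad g_1=e^{2f_0}g_0,\qquad U_{ji}=-U_{ij}-c_{ij}.$$
Then, for every ordered pair $i\ne j$:

* $|dU_{ij}|_{g_1}=1$ on a neighbourhood of $\ell_{ij}$, and $\ell_{ij}$ is a gradient line of $U_{ij}$;
* $U_{ij}$ equals $-u_i$ near the $\xi_i$ end of $\ell_{ij}$, and $u_j-c_{ij}$ near the $\xi_j$ end.

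The sectional curvatures of $g_1$ are $-1+O(\|f_0\|_{C^2})$. Choose $\epsilon_1$ so that they lie in $[-1-\epsilon,-1+\epsilon]$ and $\|f_0\|_{C^2}<\epsilon$.

### Step 3. Two-parameter families of geodesic segments

Fix $R$ so large that $u_i<R$ on $\operatorname{supp}f_0$ for every $i$. Require also that $U_{ij}=-u_i$ near the point $x_{ij}\in\ell_{ij}$ where $u_i=R$, for all $i\neq j$.

Follow the $g_1$-gradient flow of $U_{ij}$ for time $2R-c_{ij}$. This gives a local diffeomorphism $G$ from $\{u_i=R\}$ near $x_{ij}$ to $\{u_j=R\}$ near $x_{ji}$.

**Claim.** *The functions $q_i$ and $q_j\circ G$ are local coordinates on $\{u_i=R\}$, centred at $x_{ij}$.*

By symmetry we may assume $i<j$. Both functions vanish at $x_{ij}$. Since $f_0=O(|w|^2)$ along $\ell_{ij}$, the linearised gradient flow in the normal directions is $W'=AW$.

A vector killed by both differentials gives a solution $W$ that is tangent to $\Pi$, hence proportional to $e_1$, at both ends. Then $\langle AW,W\rangle$ equals $|W|^2$ at the start and $-|W|^2$ at the end. But by (14),
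$$\langle AW,W\rangle'=\langle(A'+2A^2)W,W\rangle\ge(1-\epsilon_1)|W|^2.$$
So $W=0$, which proves the claim.

Consequently there are $\eta,B>0$ and a compact set $K\supset\operatorname{supp}f_0$ with the following property. For all $i\ne j$ and $(\alpha,\beta)\in[-\eta,\eta]^2$, there is a $g_1$-geodesic segment $\sigma_{ij}(\alpha,\beta)\subset K$ of length exactly $2R-c_{ij}$ such that:

* it starts at $(u_i,p_i,q_i)=(R,P^-_{ij}(\alpha,\beta),\alpha)$, with velocity $-\nabla u_i$;
* it ends at $(u_j,p_j,q_j)=(R,P^+_{ij}(\alpha,\beta),\beta)$, with velocity $\nabla u_j$;
* the functions $P^\pm_{ij}$ are continuous and bounded in absolute value by $B$.

None of these choices involves the group, which we define next.

### Step 4. The group

For $L>0$, put
$$a_0(x,y,z)=e^L(-y,x,z),\qquad a_2=a_0^{-1},\qquad a_1=\rho a_0\rho^{-1},\qquad a_3=a_1^{-1}.$$
Substitution gives, with signs depending only on $j$,
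$$u_j\circ a_j=L-u_{\bar j},\qquad p_j\circ a_j=\pm e^Lq_{\bar j},\qquad q_j\circ a_j=\pm e^{-L}p_{\bar j}.\tag{15}$$

Consider the half-spaces
$$H_0=\{x^2+y^2+z^2>e^L\},\quad H_2=\{x^2+y^2+z^2<e^{-L}\},\quad H_1=\rho H_0,\quad H_3=\rho H_2.$$
The map $a_j$ sends the complement of $\overline{H_{\bar j}}$ onto $H_j$. For large $L$, the four half-spaces have disjoint closures, including at infinity. Then $\Gamma=\langle a_0,a_1\rangle$ is a Schottky group, with fundamental domain $\mathcal D=\mathbb H^3\setminus\bigcup_jH_j\supset B(o,L/2)$.

Take $L>2R$ so large that $K\subset\operatorname{int}\mathcal D$ and $Be^{-L}\le\eta$. Put
$$f=\sum_{\gamma\in\Gamma}f_0\circ\gamma,\qquad g=e^{2f}g_0.$$
The summands have disjoint supports, and $g=g_1$ on $\mathcal D$. So $f$ descends to a compactly supported function on $M=\Gamma\backslash\mathbb H^3$, with the required $C^2$ and curvature bounds. Since $g$ is bi-Lipschitz to $g_0$, it is complete and $\Gamma$ is convex cocompact for it.

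### Step 5. The closed geodesics

Every nontrivial conjugacy class contains a cyclically reduced word $\gamma=a_{j_1}\cdots a_{j_n}$. Take $k$ modulo $n$, and put $i_k=\overline{j_{k-1}}$, so that $i_k\ne j_k$. Write $\sigma_k=\sigma_{i_kj_k}(\alpha_k,\beta_k)$ and $P_k^\pm=P^\pm_{i_kj_k}(\alpha_k,\beta_k)$.

Let $j=j_k$, and use the coordinates $(u_j,p_j,q_j)$. The segment $\sigma_k$ ends at $(R,P_k^+,\beta_k)$. By (15), the segment $a_j\sigma_{k+1}$ starts at
$$\bigl(L-R,\ \pm e^L\alpha_{k+1},\ \pm e^{-L}P^-_{k+1}\bigr).$$
At both points the velocity is $\nabla u_j$. The two points lie on the same gradient line of $u_j$ exactly when
$$\alpha_{k+1}=\pm e^{-L}P_k^+,\qquad\beta_k=\pm e^{-L}P^-_{k+1}.\tag{16}$$
The right-hand sides define a continuous self-map of $[-\eta,\eta]^{2n}$. By Brouwer's fixed point theorem, (16) has a simultaneous solution for all $k$.

For this solution, the connecting piece of gradient line is a $g_0$-geodesic of length $L-2R$. We check that it misses $\operatorname{supp}f$.

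Its endpoints lie in $\mathcal D\cup a_j\mathcal D$. This set is $g_0$-convex, being the complement of six half-spaces. So the piece can meet only two translates of $\operatorname{supp}f_0$, namely $\operatorname{supp}f_0$ and $a_j\operatorname{supp}f_0$. On the first, $u_j<R$. On the second, $u_j>L-R$, by (15). The piece therefore misses both, and is a $g$-geodesic.

The segments $a_{j_1}\cdots a_{j_{k-1}}\sigma_k$, the connecting pieces, and their translates under $\langle\gamma\rangle$ fit together with matching velocities. They form a $g$-geodesic translated by $\gamma$. Since $g$ is negatively curved, this is the unique axis of $\gamma$. By (12), the translation length is
$$\sum_{k=1}^n\bigl((2R-c_{i_kj_k})+(L-2R)\bigr)=nL-(\log2)\,\#\{k\bmod n:\ j_k\ne j_{k-1}\}.$$
Choosing $L\in(\log2)\mathbb Z$ proves Theorem B in dimension 3.

### Step 6. Higher dimensions

Give $\mathbb R\times M$ the complete metric $dr^2+\cosh^2r\cdot g$. Its sectional curvatures are convex combinations of $-1$ and $-1+(\kappa+1)/\cosh^2r$, where $\kappa$ is a sectional curvature of $M$. So the pinching is preserved.

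The slice $\{0\}\times M$ is totally geodesic, and its inclusion is a homotopy equivalence. It therefore contains the convex core and all closed geodesics. Iterating gives examples in every dimension at least 3. ∎
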